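\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\sC}{\mathsf C}
\newcommand{\sS}{\mathsf S}
\newcommand{\sV}{\mathsf V}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Random slow bonds and Brownian motion]{The Random Walk among Slow Bonds\\ and its Distance to Brownian Motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Give the bonds of $\Z^d$, $d\ge2$, i.i.d.\ jump rates $\xi_e\in[0,1]$, and assume only that the bonds of positive rate percolate. For every such law we determine, up to logarithmic factors, how closely the random walk can be coupled with a Brownian motion in almost every environment. If the positive rates stay away from zero, the distance up to time $t$ is at most a power of $\log t$. This case includes the supercritical percolation cluster, where the best previous bound was $t^{1/3+o(1)}$. If $\bP(0<\xi_e<\eps)=\eps^{\gamma+o(1)}$, the optimal distance is $t^{1/(2+4d\gamma)+o(1)}$ when no bond is closed, and $t^{1/(2+2\gamma)+o(1)}$ otherwise. We deduce Berry--Esseen estimates on path space, with matching lower bounds.
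\end{abstract}

\maketitle

\section{Introduction}\label{s1}

Donsker's theorem says that a random walk seen from far away is a Brownian motion. The theorem of Koml\'os, Major and Tusn\'ady \cite{KMT} says how far away: the two processes can be built together so that they stay within $O(\log t)$ of each other up to time $t$. See \cite{Einmahl} for higher dimensions. The proofs use the independence of the increments, which is lost as soon as the jump rates depend on the position.

The simplest example is a walk with one slow bond. Erhard, Franco and da Silva \cite{EFS} showed that on $\Z$ its limit is the usual, the snapping out or the reflected Brownian motion, according to the strength of the bond. They also gave Berry--Esseen bounds that depend on this strength, and they pointed to functional central limit theorems in non-homogeneous media as a further goal. For other local defects see the survey \cite{Pilipenko}.

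In this paper the slow bonds have positive density and arbitrary strength: the rates on $\Z^d$, $d\geq 2$, are i.i.d.\ in $[0,1]$. This is the bounded random conductance model. Its invariance principle holds in almost every environment, by \cite{SS,BB,MP} in special cases and by Mathieu \cite{Mathieu} and Biskup and Prescott \cite{BP} in general. The speed of convergence at a fixed time was studied in \cite{Mourrat,AN} under ellipticity or moment assumptions. For rates in $\{0\}\cup[\lambda,1]$, Dario \cite{Dario} found the optimal growth of the corrector, and Dario and Gu \cite{DG} proved a local limit theorem with error $t^{-1/2+\delta}$. Much less is known about whole trajectories. The question of coupling the walk with its limit goes back to Biskup's survey \cite{Biskup}. The best answer we know is that of Gu, Su and Xu \cite{GSX}, who obtained a mean distance $t^{1/3+o(1)}$ on the percolation cluster.

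We find the optimal distance, up to a power of $\log t$, for every law of the rates. When the positive rates are bounded below it is polylogarithmic. To our knowledge this is new even for uniformly elliptic rates. When they are not, the optimal distance is the square root of the longest time for which slow bonds hold the walk. It is given by an explicit function of the law, and no moment condition is needed.

Embedding a martingale in a Brownian motion cannot give this result, since the bracket fluctuates by $\sqrt t$ and this costs $t^{1/4}$. We use instead the dyadic construction of \cite{KMT}, applied to bridges of the walk. It requires a local limit theorem whose \emph{relative} error is of order $t^{-1/2}$, far into the tails. Because of traps, such a theorem is in general false for the walk itself \cite{BKM}. We prove it for the trace of the walk outside the deep traps, with an error proportional to the square root of the depth of the remaining ones. The input is a polylogarithmic bound on the corrector, which we prove for all laws.

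Several ideas are borrowed. Passing to a trace process comes from \cite{Mathieu,BP}. Estimating the corrector through its sensitivity to a single bond follows Gloria and Otto \cite{GO}, and closing that estimate by hole filling is a known device for uniformly elliptic equations, see \cite{JO}. The passage from a bounded flow to a bounded transport is Laczkovich's \cite{Lacz}.

Section~\ref{s2} states the results. Section~\ref{s3} bounds the harmonic coordinates, and Section~\ref{s4} introduces the trace. Section~\ref{s5} proves the local limit theorem, Section~\ref{s6} builds the coupling, and Section~\ref{s7} shows that it is optimal. The known results that we use are collected in Appendix~\ref{app}.

\section{Statement of results}\label{s2}

\textbf{Notation:} the constants $C,c>0$ depend only on $d$ and on the law of the rates, and may change at each occurrence. We write $|x|$ for the supremum norm and $\Lambda(x,r)=\{y\in\Z^d:|y-x|\le r\}$. The difference of $u$ along a bond $e$ is $\nabla_eu$. On $\Z^d$, $\nabla$ is the forward gradient and $\dv$ is the backward divergence. The proofs involve a large integer $N$, and we put $L=\log N$. Then $a\lesssim b$ means that $a\le L^Cb$ for all large $N$. A quantity is \emph{negligible} if it is $O(N^{-A})$ for every $A$.\medskip

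Let $d\ge2$. Under $\bP$, the rates $\xi_e\in[0,1]$ of the nearest neighbour bonds of $\Z^d$ are i.i.d. A bond is \emph{open} if $\xi_e>0$. We assume that $\bP(\xi_e>0)>p_c(d)$, the critical value for bond percolation, and call $\mathscr C$ the infinite open cluster. Given $\xi$, the walk $X$ has generator
\[
\mathsf Lu(x)=\sum_{y\sim x}\xi_{xy}\,[u(y)-u(x)],
\]
and $\PP_x$ is its law when it starts from $x$. The strength of the slow bonds is measured by
\[
F(\eps)=\bP(0<\xi_e<\eps),\qquad
k=\begin{cases}2d,&\text{if }\bP(\xi_e=0)=0,\\ 1,&\text{if }\bP(\xi_e=0)>0.\end{cases}
\]
For $t\geq 1$ define
\begin{equation}\label{defh}
h(t)=\min\big\{h\ge1:\ F(h^{-2})^k\le h^2/t\big\}.
\end{equation}
This function is nondecreasing, and satisfies $h(t)\le\sqrt t$ and $h(2t)\le\sqrt2\,h(t)$.

\begin{theorem}\label{main}
There are constants $\sigma>0$ and $C$, and a deterministic sequence $t_j\to\infty$, such that the following holds for almost every $\xi$ with $0\in\mathscr C$. Let $X$ and a Brownian motion $B$ of covariance $\sigma^2I$ both start from $0$.
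\begin{enumerate}
\item[(i)] There is a coupling of $X$ and $B$ under which the bound
\[
\sup_{s\le t}|X_s-B_s|\;\le\;h(t)\,(\log t)^C\qquad\text{for all large }t
\]
holds both in expectation and almost surely.
\item[(ii)] Under every coupling of $X$ and $B$, almost surely,
\[
\sup_{s\le t_j}|X_s-B_s|\;\ge\;h(t_j)\,(\log t_j)^{-C}\qquad\text{for all large }j.
\]
\end{enumerate}
\end{theorem}

Thus $h$ is the optimal rate of strong approximation, up to logarithms. Solving \eqref{defh} gives three regimes.
\begin{itemize}
\item If $F(\eps)=0$ for some $\eps>0$, the distance is at most $(\log t)^C$. This covers supercritical percolation and uniformly elliptic rates. The same holds if $F(\eps)\le\exp(-\eps^{-a})$ for some $a>0$ and all small $\eps$.
\item If $F(\eps)=\eps^{\gamma+o(1)}$ with $\gamma>0$, the optimal distance is $t^{1/(2+2k\gamma)+o(1)}$.
\item If $F(\eps)=\eps^{o(1)}$, no coupling achieves $t^{a}$ with $a<1/2$, although the invariance principle holds.
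\end{itemize}

As in \cite{EFS}, we also measure the speed of convergence in the dual bounded Lipschitz metric, but we do so on path space. Let $d_{\rm BL}(\mu,\nu)$ be the supremum of $|\int\Psi\,d\mu-\int\Psi\,d\nu|$ over measurable $\Psi:\mathscr D([0,1],\R^d)\to[-1,1]$ that are $1$-Lipschitz for the uniform norm.

\begin{theorem}[Berry--Esseen estimates]\label{BE}
Let $\mu_n^\xi$ be the law of $\{n^{-1}X_{tn^2}:t\in[0,1]\}$ under $\PP_0$, and let $\mu$ be the law of $B$ on $[0,1]$. For almost every $\xi$ with $0\in\mathscr C$,
\[
\frac{h(n^2)}{n}\,(\log n)^{-C}\;\le\;d_{\rm BL}(\mu^\xi_n,\mu)\;\le\;\frac{h(n^2)}{n}\,(\log n)^{C},
\]
where the upper bound holds for all large $n$ and the lower bound for infinitely many $n$.
\end{theorem}

Here is the intuition behind \eqref{defh}. A site whose open bonds all have rate about $h^{-2}$ holds the walk for a time $h^2$. During that time a Brownian motion moves by $h$. To make such a site one needs $k$ slow bonds, so their density is about $F(h^{-2})^k$. A walk that passes next to one enters it with probability $h^{-2}$. Hence the walk is caught before time $t$ when $t\,h^{-2}F(h^{-2})^k\ge1$. Theorem~\ref{main} says that, up to logarithms, nothing else separates $X$ from $B$.

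\begin{remark}\rm
We do not determine the best power of the logarithm. In particular we do not know whether the distance on the percolation cluster is $O(\log t)$.
\end{remark}

\section{Harmonic coordinates}\label{s3}

\subsection{Good environments}
Let $\eps_0$ and $\kappa$ be as in Proposition~\ref{perc}, and call a bond \emph{strong} if $\xi_e\ge\eps_0$. Let $N$ be a large power of two, and let $R$ be the least power of two with $R^\kappa\ge L^4$. So $R\lesssim1$. Denote by $\sC$ the set of sites whose open cluster has diameter at least $R$, and by $\sS\subset\sC$ the set of those whose strong cluster does. The \emph{holes} are the components of $\sC\setminus\sS$ for the open bonds.

Let $\xi^N$ be the $N$-periodic environment that agrees with $\xi$ on the bonds $\{x,x+e_j\}$ with $x\in[-N/2,N/2)^d$. We call it \emph{good} if all its holes have diameter less than $R$ and, for every cube $Q$ of side $R$ and every function $u$,
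\begin{equation}\label{good}
|\sS\cap Q|\ge c_0R^d,\qquad
\min_a\sum_{x\in\sS\cap3Q}(u(x)-a)^2\le C_0R^2\sum_e(\nabla_eu)^2 .
\end{equation}
Here $3Q$ is the concentric cube of side $3R$, and $e$ runs over the strong bonds of $\sS$ within distance $C_0R$ of $Q$. Each of these conditions involves only the bonds in a box of side $CR$, where $\xi^N$ is i.i.d. So Proposition~\ref{perc} and a union bound show that $\xi^N$ is good with probability at least $1-e^{-L^3}$. Until Section~\ref{s62} all objects refer to $\xi^N$, and we drop the superscript.

In a good environment, \eqref{good} implies that two sites of $\sS$ at distance $\lesssim1$ are joined by a strong path that stays within distance $\lesssim 1$. Every hole is attached to $\sS$ by an open bond. So $\sC$ is connected and is the only infinite open cluster. If $\mathsf Lu=0$ on a hole, each value of $u$ there is a convex combination of values at adjacent sites of $\sS$. Consequently, if $\mathsf Lu=0$ on $\sC\setminus\sS$, then
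\begin{equation}\label{loc}
u(x)-u(y)=\sum_ea_{xy}(e)\,\nabla_eu\qquad\text{for }x,y\in\sC,\ |x-y|\lesssim1 .
\end{equation}
The sum runs over strong bonds of $\sS$ at distance $\lesssim1$ from $x$. The coefficients are $\lesssim1$, and can be chosen as translation covariant functions of the rates at distance $\lesssim1$ from $x$.

For $x\in\Z^d$ let $[x]$ be the nearest site of $\sS$, with ties broken covariantly, and put $\tilde u(x)=u([x])$. Let $\cE_A(u)$ be the sum of $\xi_e|\nabla_eu|^2$ over the bonds inside $A\cap\sC$, and let $\cE(u)$ be this sum over one period. The same symbols denote the associated bilinear forms.

The \emph{harmonic coordinates} are the map $\varphi(x)=x+\chi(x)$ from $\sC$ to $\R^d$ whose components minimize $\cE$ among periodic $\chi$. Thus $\mathsf L\varphi=0$ on $\sC$ and $\cE(\varphi_i)\le N^d$. We normalize $\chi$ so that $\tilde\chi$ has spatial mean zero. Put
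\[
M=1+\max\{|\nabla_e\varphi|:\ e\text{ a strong bond of }\sS\}\le CN^{d/2}.
\]
If the environment is not good, we set $M=1$ and let all other random quantities of this section be zero. We write $\|\cdot\|_{\star}$ for the norm of $L^p(\bP)$ with $p=L$. It has two convenient properties:
\begin{equation}\label{star}
\Big\|\max_{i\le dN^d}|Z_i|\Big\|_\star\le C\max_i\|Z_i\|_\star,\qquad \bP\big(|Z|>e\|Z\|_\star\big)\le N^{-1}.
\end{equation}

\subsection{Concentration}
A \emph{local linear field} is a family $\psi_x=a_x+\sum_ea_x(e)\cdot\nabla_e\varphi$, $x\in\Z^d$, in which the bonds $e$ and the coefficients $a_x$, $a_x(e)$ have the properties listed after \eqref{loc}.

\begin{lemma}\label{conc}
For a local linear field $\psi$ and a deterministic function $g$ on the torus $(\Z/N\Z)^d$,
\[
\Big\|\sum_xg(x)(\psi_x-\bE\psi_0)\Big\|_\star\lesssim\|M\|_\star\,\|g\|_2 .
\]
\end{lemma}

\begin{proof}
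We apply Proposition~\ref{BBLM} to $Z=\sum_xg(x)\psi_x$. Resample the rate of a bond $f$ of the torus, and mark the new objects with a prime. Always $|Z|\le N^C\|g\|_2$. So the event that one of the environments involved is not good contributes a negligible multiple of $\|g\|_2$, and we may assume that all are good. Let $g_f$ be the sum of $|g(x)|$ over the sites $x$ whose coefficients can depend on $\xi_f$. Then $\sum_fg_f^2\lesssim\|g\|_2^2$.

Suppose first that $\sC\ne\sC'$. Then $f$ is closed in one environment, while in the other it is the only bond attaching some finite cluster to the infinite one. A harmonic function is constant on such a dead end. Hence $\varphi-\varphi'$ is constant on $\sC\cap\sC'$, and $|Z-Z'|\lesssim(M+M')g_f$.

Suppose now that $\sC=\sC'$, and put $\mathbf g(e)=\sum_xg(x)a_x(e)$. By \eqref{loc} applied to $\varphi'$,
\[
\Big|Z'-Z-\sum_e\mathbf g(e)\cdot\nabla_e(\varphi'-\varphi)\Big|\lesssim M'g_f .
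\]
Let $v:\sC\to\R^d$ be periodic and satisfy $\sum_e\xi_e\nabla_ev\cdot\nabla_ew=\sum_e\mathbf g(e)\cdot\nabla_ew$ for all periodic $w$. This function does not depend on $f$. Since $\mathbf g$ lives on strong bonds of $\sS$, we have $\cE(v)\le C\|\mathbf g\|_2^2\lesssim\|g\|_2^2$, and $\mathsf Lv=0$ on the holes. By \eqref{loc},
\[
\sum_{f\subset\sC}|\nabla_fv|^2\lesssim\|g\|_2^2 ,
\]
where the sum includes the weak and the closed bonds. Testing the equations of $\varphi$ and $\varphi'$ against $v$ gives
\[
\sum_e\mathbf g(e)\cdot\nabla_e(\varphi'-\varphi)=\sum_e\xi_e\nabla_ev\cdot\nabla_e(\varphi'-\varphi)=(\xi_f-\xi'_f)\,\nabla_f\varphi'\cdot\nabla_fv .
\]
The right side is read as zero if $f\not\subset\sC$. Otherwise it is $\lesssim M'|\nabla_fv|$ in absolute value.

Summing over $f$, we get $\sum_f(Z-Z^f)^2\lesssim(M+\max_fM^f)^2\|g\|_2^2$, where the superscript indicates the resampled bond. Each $M^f$ has the law of $M$, so \eqref{star} finishes the proof.
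\end{proof}

Let $G$ be the mean zero Green function of the torus. For periodic $u$ with spatial mean $\bar u$,
\begin{equation}\label{green}
u-\bar u=-\dv(\nabla G*u)=-\dv(G*\nabla u).
\end{equation}
If $\lambda_r$ is the uniform probability on a cube of side $r\le N$, then
\begin{equation}\label{greenb}
\|\nabla G*\lambda_r\|_2^2\le CL\,r^{2-d},
\end{equation}
as one sees by splitting the Fourier sum at frequency $1/r$.

\subsection{The bound on the corrector}

\begin{proposition}\label{corr}
We have $\|M\|_\star\lesssim1$ and $\|\max_{\sC}|\chi|\|_\star\lesssim1$.
\end{proposition}

\begin{proof}
By \eqref{loc}, each component of $\nabla\tilde\chi$ is a local linear field. Its spatial mean is zero, hence so is its expectation. Let $A_ru(x)$ be the average of $u$ over $x+[0,r)^d$. Lemma~\ref{conc} and \eqref{star}--\eqref{greenb} give
\begin{equation}\label{avg}
\big\|\max_x|A_r\tilde\chi(x)|\big\|_\star\lesssim r^{1-d/2}\|M\|_\star ,\qquad 1\le r\le N.
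\end{equation}
With $r=1$ and \eqref{loc}, this reduces the second claim to the first.

For a cutoff $\eta$ and $a\in\R^d$, harmonicity of $\varphi$ gives
\[
\sum_e\xi_e|\nabla_e(\eta(\varphi-a))|^2=\sum_{e=\{y,z\}}\xi_e(\nabla_e\eta)^2\,(\varphi(y)-a)\cdot(\varphi(z)-a).
\]
Since $\xi_e\le1$, we obtain Caccioppoli's inequality: with $\mathcal A=\Lambda(x,2\rho)\setminus\Lambda(x,\rho-1)$,
\begin{equation}\label{cacc}
\cE_{\Lambda(x,\rho)}(\varphi)\le C\rho^{-2}\min_a\sum_{y\in\sC\cap\mathcal A}|\varphi(y)-a|^2 .
\end{equation}
We use it twice. Write $\cE_*(\rho)=\max_x\cE_{\Lambda(x,\rho)}(\varphi)$.

\emph{Hole filling.} Tile $\Z^d$ by cubes $Q$ of side $R$, and let $m_Q$ be the mean of $\varphi$ on $\sS\cap Q$. By \eqref{good}, adjacent cubes satisfy
\begin{equation}\label{coarse}
R^d|m_Q-m_{Q'}|^2\le CR^2\,\cE_{Q^+}(\varphi),
\end{equation}
where $Q^+$ is the $C_0R$-neighbourhood of $Q$. These neighbourhoods have bounded overlap. By \eqref{loc}, for $y\in\sC\cap Q$ the quantity $|\varphi(y)-m_Q|^2$ is $\lesssim$ the energy at distance $\lesssim1$ from $y$. The cubes that meet $\mathcal A$ form a lattice annulus, on which the Poincar\'e inequality holds with constant $C(\rho/R)^2$ because $d\ge2$. So there is $\rho_0\lesssim1$ such that, for $\rho\ge\rho_0$,
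\[
\min_a\sum_{\sC\cap\mathcal A}|\varphi-a|^2\le(C\rho^2+L^C)\big[\cE_{\Lambda(x,4\rho)}(\varphi)-\cE_{\Lambda(x,\rho/2)}(\varphi)\big].
\]
Increase $\rho_0$ so that the term $L^C$ is at most $\rho_0^2$. With \eqref{cacc} we get $\cE_{\Lambda(x,\rho/2)}(\varphi)\le\frac C{C+1}\cE_{\Lambda(x,4\rho)}(\varphi)$. Iterating, we find $\alpha>0$, independent of $N$, such that
\begin{equation}\label{hole}
M\le1+C\cE_*(\rho_0)^{1/2}\le1+C(\rho_0/\rho)^\alpha\,\cE_*(\rho)^{1/2},\qquad\rho\ge\rho_0 .
\end{equation}

\emph{Energy at scale $\rho$.} Let $1\le r\le\rho\le N$ and $\rho\ge\rho_0$. For $y\in\sC\cap\Lambda(x,2\rho)$,
\[
|\varphi(y)-x|\le|\varphi(y)-A_r\tilde\varphi(y)|+|A_r\tilde\chi(y)|+C\rho .
\]
By \eqref{loc} and the Poincar\'e inequality of $\Z^d$, the squares of the first term add up to $\lesssim r^2\cE_*(4\rho)\le Cr^2\cE_*(\rho)$, after increasing $\rho_0$ if needed. Taking $a=x$ in \eqref{cacc} gives
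\[
\cE_*(\rho)\le L^{C}(r/\rho)^2\cE_*(\rho)+C\rho^{d-2}\max_y|A_r\tilde\chi(y)|^2+C\rho^d .
\]
Choose $r=\lfloor\rho L^{-C_1}\rfloor$, with $C_1$ so large that the first term can be absorbed. By \eqref{avg}, for $\max(\rho_0,L^{C_1})\le\rho\le N$,
\[
\|\cE_*(\rho)^{1/2}\|_\star\le C\rho^{d/2}+L^{C_2}\|M\|_\star ,
\]
where $C_2$ does not depend on $\rho$. Insert this in \eqref{hole}, and take for $\rho$ a power of $L$ such that $C(\rho_0/\rho)^\alpha L^{C_2}\le1/2$. Since $\|M\|_\star$ is finite, we conclude that $\|M\|_\star\le2+C\rho^{d/2}\lesssim1$.
\end{proof}

By the symmetries of the torus, $2N^{-d}\,\bE\,\cE(\varphi_i,\varphi_j)=a_N\delta_{ij}$ for some number $a_N$.

\begin{lemma}\label{aN}
There is $a_\infty>0$ such that $|a_N-a_\infty|\lesssim N^{-1}$.
\end{lemma}

\begin{proof}
Let $\varphi$ and $\varphi'$ correspond to the periods $N$ and $2N$, and let $Q=[-N/4,N/4)^d$. When both environments are good, their infinite clusters agree near $Q$. Then
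\[
\cE_Q(\varphi_1)-\cE_Q(\varphi'_1)=\cE_Q(\varphi_1+\varphi_1',\ \chi_1-\chi_1').
\]
As $\varphi_1+\varphi'_1$ is harmonic, the right side reduces to a sum over the bonds that leave $Q$. By Proposition~\ref{corr} its mean is $\lesssim N^{d-1}$ in absolute value. By stationarity, the mean of the left side is $\frac12(a_N-a_{2N})|Q|+O(N^{d-1})$. Hence $|a_N-a_{2N}|\lesssim N^{-1}$, and we sum over powers of two.

For positivity, note that $m_{Q+Ne_1}-m_Q=Ne_1$ for each tile $Q$. Summing \eqref{coarse} along the rows of tiles and using the Cauchy--Schwarz inequality gives $\cE(\varphi)\ge cN^d$.
\end{proof}

The variance in Theorem~\ref{main} is $\sigma^2=a_\infty/\bP(0\in\mathscr C)$.

\section{The walk outside the deep traps}\label{s4}

Fix a time horizon $T$ that is a large power of two, and set
\[
N=T^2,\qquad h=h(T),\qquad\eps=\min\{\eps_0,h^{-2}\}.
\]
Let $\sV$ be the set of sites whose cluster of bonds with rate at least $\eps$ has diameter at least $R$. Then $\sS\subset\sV\subset\sC$. If $0\in\sC\setminus\sV$, the boundary of that cluster consists of at least $2d$ bonds of rate less than $\eps$, all within distance $R+1$ of the origin. At least one of them is open, and almost surely all are if $k=2d$. By \eqref{defh},
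\begin{equation}\label{trap}
\bP(0\in\sC\setminus\sV)\le\big(CR^dF(\eps)\big)^k\lesssim h^2/T .
\end{equation}

In a good environment let $Y$ be the trace of the walk on $\sV$, obtained by deleting the time spent in $\sC\setminus\sV$. Its jump rates are
\[
\hat\xi_{xy}=\sum_{z\sim x}\xi_{xz}\,\PP_z(\text{the first visit to }\sV\text{ is at }y),\qquad x,y\in\sV .
\]
They are symmetric, have range $\lesssim1$ and are determined by the nearby rates. They satisfy $\hat\xi_{xy}\ge\xi_{xy}$ and $\sum_y\hat\xi_{xy}\le2d$. Moreover $\varphi(Y_t)$ is a martingale. Put
\[
\hat\cE(u)=\frac12\sum_{x,y\in\sV}\hat\xi_{xy}(u(y)-u(x))^2,\qquad
\Gamma(x)=\sum_y\hat\xi_{xy}\,(\varphi(y)-\varphi(x))^{\otimes2},
\]
and let $\theta\ge c_0$ be the density of the periodic set $\sV$.

\begin{proposition}\label{H}
With probability at least $1-C/N$, the environment is good and has the following properties.
\begin{enumerate}
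\item[(H1)] $|\varphi(x)-x|\lesssim1$ on $\sV$.
\item[(H2)] For $u\in\ell^2(\sV)$, $\ \|\nabla\tilde u\|_{2}^2\lesssim\hat\cE(u)$ and $\|u-\tilde u\|^2_{\ell^2(\sV)}\lesssim h^2\hat\cE(u)$.
\item[(H3)] There are probability densities $k_x$ on $\R^d$, $x\in\sV$, each supported at distance $\lesssim1$ from $x$, with $\sum_xk_x\equiv\theta$.
\item[(H4)] On $\Z^d$ we have $\one_\sV(\Gamma-\sigma^2I)=\dv b+\beta$, where $\sup|b|\lesssim1$ and $\beta$ is a constant matrix with $|\beta|\lesssim h/\sqrt T$.
\end{enumerate}
\end{proposition}

\begin{proof}
Property (H1) follows from Proposition~\ref{corr} and \eqref{star}.

Property (H2) holds in every good environment. The sites $[x]$ and $[x+e_j]$ are joined by a strong path of length $\lesssim1$. A site $x\in\sV$ is joined to $[x]$ by a path in $\sV$ of length $\lesssim1$ whose rates are at least $\eps$, because the holes have diameter less than $R$. Apply the Cauchy--Schwarz inequality along these paths.

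Next, let $\psi$ be a local linear field. By Lemma~\ref{conc}, Proposition~\ref{corr} and \eqref{star}--\eqref{greenb}, with probability at least $1-C/N$,
\begin{equation}\label{flow}
\psi=\bar\psi+\dv b,\qquad\sup|b|\lesssim1,\qquad|\bar\psi-\bE\psi_0|\lesssim N^{-d/2}.
\end{equation}

Apply this to $\psi=\one_\sV$, so that $\bar\psi=\theta$. Tile the torus by cubes of side $r$. Given $A\subset\sV$, let $A'$ be the union of the tiles that meet $A$, and let $A''$ be obtained by adding the adjacent tiles. If $|\partial A'|$ is the number of bonds leaving $A'$, then
\[
|A|\le\theta|A'|+|\partial A'|\sup|b|,\qquad|A''|\ge|A'|+\frac r{2d}|\partial A'| .
\]
So for some power of two $r\lesssim1$ we have $|A|\le\theta|A''|$ for all $A$. By Hall's theorem, a unit mass at each site of $\sV$ can be moved by at most $2r$ so that every site receives $\theta$. Spreading the mass over unit cubes gives (H3).

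For (H4), harmonicity of $\varphi$ gives
\[
\one_\sV\Gamma_{ij}(x)=\psi^{ij}_x+\one_\sV(x)\sum_y\hat\xi_{xy}(\varphi_i(y)-\varphi_i(x))(\chi_j(y)+\chi_j(x)),
\]
where $\psi_x^{ij}=\one_\sV(x)\sum_y\hat\xi_{xy}(\varphi_i(y)-\varphi_i(x))(y_j-x_j)$. The terms of the displayed sum are antisymmetric in $(x,y)$, and have size and range $\lesssim1$. Routing them along lattice paths shows that the sum is the divergence of a periodic field of size $\lesssim1$. By \eqref{loc}, $\psi^{ij}$ is a local linear field. Its spatial mean equals that of $\one_\sV\Gamma_{ij}$. This mean is $2N^{-d}\cE(\varphi_i,\varphi_j)$, because the trace form of a function is the energy of its harmonic extension. So $\bE\psi^{ij}_0=a_N\delta_{ij}$. Now \eqref{flow}, for $\psi^{ij}$ and for $\one_\sV$, yields the decomposition in (H4), with
\[
|\beta|\lesssim N^{-d/2}+|a_N-\sigma^2\bP(0\in\sV)| .
\]
By Lemma~\ref{aN}, Proposition~\ref{perc}(a) and \eqref{trap}, this is $\lesssim N^{-1}+h^2/T\lesssim h/\sqrt T$.
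\end{proof}

\section{Local CLT with relative error}\label{s5}

In this section we fix an environment as in Proposition~\ref{H}, and all estimates are uniform in $x,y\in\sV$. Let $p_t(x,y)$ be the transition probability of $Y$, which is symmetric. Let $P_t$ be the semigroup of $B$, and let $\theta g_t(v)$ be the density of $B_t$.

The martingale $\varphi(Y_t)$ has jumps of size $\lesssim1$, which occur at rate at most $2d$. The exponential martingale, Doob's inequality and (H1) give a number $1\le K\lesssim1$ such that
\begin{equation}\label{tail}
\EE_x\exp\Big\{\frac1{K\sqrt t}\sup_{s\le t}|Y_s-x|\Big\}\le C,\qquad t\ge1 .
\end{equation}
In particular, the mass of $p_t(x,\cdot)$ beyond distance $L^2K\sqrt t$ is negligible for $t\ge 1$.

Below, $t_1\lesssim h^2$ denotes $h^2$ times a sufficiently large power of $L$.

\begin{lemma}\label{nash}
For $t_1\le t\le T$, the function $u=p_t(x,\cdot)$ satisfies
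\[
\|u\|_\infty\lesssim t^{-d/2},\qquad\|\nabla\tilde u\|_1\lesssim t^{-1/2},\qquad\|u-\tilde u\|_{\ell^1(\sV)}\lesssim h\,t^{-1/2}.
\]
\end{lemma}

\begin{proof}
Apply Nash's inequality on $\Z^d$ to $\tilde w$, and note that $\|\tilde w\|_1\lesssim\|w\|_1$. By (H2) there is $K_1\lesssim1$ such that
\[
\|w\|_2^2\le2K_1\ell^2\hat\cE(w)+K_1\ell^{-d}\|w\|_1^2\qquad\text{for all }w\in\ell^1(\sV),\ \ell\ge h .
\]
The function $y(s)=\|p_s(x,\cdot)\|_2^2$ has derivative $-2\hat\cE(p_s(x,\cdot))$. Hence $y(s)\le e^{-s/(K_1\ell^2)}+K_1\ell^{-d}$. The choice $\ell=L^{-1}\sqrt{s/K_1}$ gives $y(t/2)\lesssim t^{-d/2}$. The first bound follows by the semigroup property. By the spectral theorem, $\hat\cE(u)\le t^{-1}y(t/2)$. The other two bounds then follow from (H2) and the Cauchy--Schwarz inequality on $\Lambda(x,2L^2K\sqrt t)$, since the contribution from outside this box is negligible.
\end{proof}

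Let $\mathcal F_t$ be the set of $f\in C^3(\R^d)$ with $\|D^jf\|_\infty\le t^{-j/2}$ for $0\le j\le3$. For $f\in\mathcal F_t$, $t\ge t_1$ and $v\in\R^d$, averaging the term of index $z$ against $k_z$ in (H3) gives
\begin{equation}\label{riem}
\Big|\sum_{z\in\sV}g_t(z-v)f(z)-P_tf(v)\Big|\lesssim t^{-1/2}.
\end{equation}

\begin{lemma}\label{smooth}
For $t_1\le t\le T$ and $f\in\mathcal F_t$, we have $|\EE_xf(Y_t)-P_tf(x)|\lesssim h/\sqrt t$.
\end{lemma}

\begin{proof}
Let $f_s=P_{t-s}f\in\mathcal F_t$. Apply Dynkin's formula to $f_s(\varphi(Y_s))$ and expand to second order. The first order term vanishes by harmonicity. By (H1), up to an error $\lesssim t^{-1/2}$, the difference to be estimated is
\[
\frac12\int_0^t\sum_{y\in\sV}p_s(x,y)\,(\Gamma(y)-\sigma^2I):D^2f_s(y)\,ds .
\]
We claim that the integrand is $\lesssim h/(t\sqrt s)$ in absolute value, which proves the lemma. For $s\le t_1$ this is clear, since $|\Gamma|\lesssim1$. For $s\geq t_1$, replace $u=p_s(x,\cdot)$ by $\tilde u$. By Lemma~\ref{nash} this costs $\lesssim h/(t\sqrt s)$. Then use (H4) and sum by parts. What remains is
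\[
\lesssim\ \|\nabla\tilde u\|_1\,t^{-1}+t^{-3/2}+hT^{-1/2}t^{-1}\ \lesssim\ \frac h{t\sqrt s}\,.\qedhere
\]
\end{proof}

\begin{proposition}\label{abs}
For $t_1\le t\le T$, we have $|p_t(x,y)-g_t(x-y)|\lesssim h\,t^{-(d+1)/2}$.
\end{proposition}

\begin{proof}
Put $w_t(x,y)=p_t(x,y)-g_t(x-y)$ and $e(t)=t^{d/2}\sup|w_t|$. By Lemma~\ref{nash}, $e(t)\lesssim1$. For $2t\le T$,
\[
w_{2t}(x,y)=\sum_zw_t(x,z)\,p_t(y,z)+\Big[\sum_zp_t(y,z)g_t(x-z)-g_{2t}(x-y)\Big].
\]
By Lemma~\ref{smooth}, the bracket is $\lesssim h\,t^{-(d+1)/2}$ in absolute value.

Let $u=p_t(y,\cdot)$ and $q(v)=\sum_z\tilde u(z)\zeta_\ell(v-z)$, where $\zeta_\ell\ge 0$ is a smooth bump of width $\ell\geq 1$ whose sum over $\Z^d$ is one. By Lemma~\ref{nash}, $\|u-q\|_{\ell^1(\sV)}\lesssim(h+\ell)/\sqrt t$. Take $\ell=\sqrt t\,L^{-C}$. If $C$ and then $t_1$ are large enough, this norm is at most $2^{-d-1}$. Also $\|D^jq\|_\infty\lesssim t^{-(d+j)/2}$ for $j\le3$. So Lemma~\ref{smooth} and \eqref{riem} give $|\sum_zw_t(x,z)q(z)|\lesssim h\,t^{-(d+1)/2}$. Altogether,
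\[
e(2t)\le2^{d/2}2^{-d-1}e(t)+L^Ch/\sqrt t\le\tfrac14e(t)+L^Ch/\sqrt t .
\]
Since $\sqrt t\,e(t)\lesssim h$ on $[t_1,2t_1]$, the same bound follows up to time $T$ by induction.
\end{proof}

Among the $T/t$ bridges of length $t$, some have very unlikely endpoints. For them an absolute error is of no use, so we improve it to a relative one.

\begin{proposition}\label{rel}
For every $A$ there is $C_A$ such that, if $L^{C_A}h^2\le t\le T$ and $|x-y|\le L^A\sqrt t$, then
\[
\Big|\frac{p_t(x,y)}{g_t(x-y)}-1\Big|\le L^{C_A}\frac h{\sqrt t}\,.
\]
\end{proposition}

\begin{proof}
Here the constants may depend on $A$. Let $\lambda=(y-x)/(\sigma^2t)$ and $s=t/m$, where the integer $m\lesssim1$ is so large that $d|\lambda|L^2K\sqrt s\le1$ for all admissible $x,y$. We take $C_A$ so large that $s\ge t_1$. Define kernels on $\sV$ by
\[
\Pi(z,z')=p_s(z,z')\,e^{\lambda\cdot(z'-z)-\sigma^2\lambda\cdot\lambda s/2},\qquad
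G_j(z,z')=g_{js}(z'-z-\sigma^2js\lambda).
\]
The kernel $G_j$ is $g_{js}$ tilted by the corresponding exponential. Hence
\[
\frac{p_t(x,y)}{g_t(x-y)}=\frac{\Pi^m(x,y)}{G_m(x,y)},\qquad G_m(x,y)=g_t(0)\ge ct^{-d/2}.
\]
For $|z'-z|\le L^2K\sqrt s$ the tilting factor is at most $e$. Beyond this distance the masses of $\Pi(z,\cdot)$ and $G_1(z,\cdot)$ are negligible, by \eqref{tail} and the Gaussian tail. So Proposition~\ref{abs} and \eqref{riem} give a number $\delta\lesssim h/\sqrt t$ such that
\[
\sum_{z'}|\Pi-G_1|(z,z')\le\delta,\qquad\sum_{z'}\Pi(z,z')\le1+\delta,
\]
\[
\sup|\Pi-G_1|\le\delta s^{-d/2},\qquad\sup|G_1G_j-G_{j+1}|\le\delta s^{-d/2}\quad(j<m).
\]
Now use the identity
\[
\Pi^{j+1}-G_{j+1}=\Pi(\Pi^j-G_j)+(\Pi-G_1)G_j+(G_1G_j-G_{j+1}).
\]
By induction, $\sup|\Pi^m-G_m|\le Cm\delta(1+\delta)^ms^{-d/2}$. For large $C_A$ we have $m\delta\le1$, and this bound is $\lesssim h\,t^{-(d+1)/2}$.
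\end{proof}

\section{Construction of the coupling}\label{s6}

\subsection{The trace}

\begin{proposition}\label{dyadic}
In an environment as in Proposition~\ref{H}, the processes $Y$ and $B$ started from any $x\in\sV$ can be coupled so that $\sup_{t\le T}|Y_t-B_t|\lesssim h$, outside an event whose probability is negligible uniformly in $x$.
\end{proposition}

\begin{proof}
Put $K_2=L^2K$ and $K_3=KK_2^3$. Let $t_2\lesssim h^2$ be $h^2$ times a sufficiently large power of $L$. If $T\le2t_2$, any coupling will do, by \eqref{tail}. So assume $T>2t_2$.

\emph{One midpoint.} Let $t_2\le t\le T/2$, and let $x,y\in\sV$ satisfy $|x-y|\le2K_2\sqrt t$. Given $Y_0=x$ and $Y_{2t}=y$, the law of $Y_t$ is
\[
\pi(z)=\frac{p_t(x,z)\,p_t(z,y)}{p_{2t}(x,y)} .
\]
Let $\gamma$ be the Gaussian density with mean $(x+y)/2$ and covariance $\frac12\sigma^2tI$. By Proposition~\ref{rel}, $\theta\pi(z)/\gamma(z)=1+O(L^Ch/\sqrt t)$ for $|z-x|\le K_3\sqrt t$. The same proposition gives $p_{2t}(x,y)\ge ct^{-d/2}e^{-CK_2^2}$. Hence, by \eqref{tail},
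\[
\pi\big(|z-x|>K_3\sqrt t/4\big)\le Ct^{d/2}e^{CK_2^2-K_2^3/4},
\]
which is negligible.

Let $\pi'=\sum_z\pi(z)k_z$. By (H3), $\pi'$ is obtained from $\pi$ by a displacement $\lesssim1$. On $D=\{v:|v-x|\le K_3\sqrt t/2\}$ it satisfies $|\pi'/\gamma-1|\lesssim h/\sqrt t$. Both $\pi'$ and $\gamma$ give negligible mass to $D^c$. So by Lemma~\ref{gauss} there is a coupling $(Z,W)$ of $\pi$ and $\gamma$ with $|Z-W|\lesssim h$ outside an event of negligible probability. The same argument couples $Y_T$ with $B_T$.

\emph{The dyadic scheme.} Start from this coupling of $Y_T$ and $B_T$. Suppose that both processes are defined at the multiples of $2t$, where $t=2^{-i}T\geq t_2$. For each interval $[a,a+2t]$ of this grid, independently given the values already constructed, draw $(Z,W)$ as above with $x=Y_a$ and $y=Y_{a+2t}$. If $|x-y|>2K_2\sqrt t$, draw $Z$ and $W$ independently. Set
\[
Y_{a+t}=Z,\qquad B_{a+t}=\tfrac12(B_a+B_{a+2t})+W-\tfrac12(x+y).
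\]
Given the values already constructed, $W-\frac12(x+y)$ is a centred Gaussian vector of covariance $\frac12\sigma^2tI$. So both processes have the correct law at the multiples of $t$. Moreover,
\[
Y_{a+t}-B_{a+t}=\tfrac12(Y_a-B_a)+\tfrac12(Y_{a+2t}-B_{a+2t})+(Z-W).
\]
There are at most $T$ intervals in all. By \eqref{tail} and a union bound, outside an event of negligible probability every one of them has $|x-y|\le2K_2\sqrt t$ and $|Z-W|\lesssim h$. The largest error then grows by $\lesssim h$ at each of at most $L$ levels.

Stop when the mesh is in $[t_2,2t_2)$, and fill in each process with its own bridges. By \eqref{tail} and its Brownian analogue, both processes oscillate by $\lesssim h$ on all the remaining intervals, outside an event of negligible probability.
\end{proof}

\subsection{Proof of Theorem \ref{main}(i)}\label{s62}
We return to the original environment $\xi$. For each dyadic $T$ let $\sV_T$ be the set defined from $\xi$ by the rule of Section~\ref{s4}. It agrees with the periodic set $\sV$ on $\Lambda(0,N/4)$. By the Borel--Cantelli lemma, almost surely Proposition~\ref{H} applies for all large $T$. Fix such a $T$, and a starting point $x\in\mathscr C$ with $|x|\le N/8$.

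The walk jumps at rate at most $2d$, and $N=T^2$. So, outside an event of negligible probability, it stays in $\Lambda(0,N/4)$ up to time $T$ and agrees there with the periodic walk. Let $Y$ be the trace of the latter. Given $Y_0$, couple $Y-Y_0$ by Proposition~\ref{dyadic} with a Brownian motion $B$ started from $0$. Let
\[
D_t=\int_0^t\one\{X_s\notin\sV_T\}\,ds .
\]
The holes have diameter less than $R$, so $|Y_0-x|\lesssim1$ and $|X_t-Y_{t-D_t}|\lesssim1$ for $t\le T$. Outside an event of negligible probability, $|B_t-B_s|\le L(1+\sqrt{|t-s|})$ for all $s,t\le T$. Therefore
\[
\sup_{t\le T}|X_t-x-B_t|\lesssim h(T)+\sqrt{D_T}
\]
outside such an event. The second moment of the left side is at most $CT^2$, so
\begin{equation}\label{block}
\EE\sup_{t\le T}|X_t-x-B_t|\lesssim h(T)+(\EE_xD_T)^{1/2}.
\end{equation}

Now start from $0$, and use this coupling for the increments on each interval $[T,2T]$, conditionally on the past, with $x=X_T$. If $T$ is too small or $|X_T|>N/8$, use independent increments. The resulting process $B$ is a Brownian motion. By \eqref{block}, the mean error added on $[T,2T]$ is $\lesssim h(T)+\Delta_T^{1/2}$, where
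\[
\Delta_T=\int_T^{2T}\PP_0(X_t\notin\sV_T)\,dt .
\]
The transition probabilities of $X$ are symmetric and the environment is stationary. So by \eqref{trap},
\[
\bE[\Delta_T;\,0\in\mathscr C]=T\,\bP(0\in\mathscr C\setminus\sV_T)\lesssim h(T)^2 .
\]
By Markov's inequality and the Borel--Cantelli lemma, almost surely on $\{0\in\mathscr C\}$ we have $\Delta_T\le h(T)^2(\log T)^C$ for all large dyadic $T$. Summing over $T\le t$ proves the bound in expectation. The almost sure bound follows, with a larger $C$, by the same two tools along $t=2^j$.\qed

\medskip
The upper bound in Theorem~\ref{BE} follows from the bound in expectation at $t=n^2$, by Brownian scaling.

\section{Lower bounds}\label{s7}

Suppose first that $F$ vanishes near zero, so that $h$ is bounded. Then Theorem~\ref{main}(ii) holds because $X$ jumps and $B$ does not. The lower bound in Theorem~\ref{BE} follows by testing against the distance from the endpoint of the path to $n^{-1}\Z^d$. From now on we assume that $F(\eps)>0$ for all $\eps>0$.

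\begin{lemma}\label{range}
Almost surely on $\{0\in\mathscr C\}$, the walk visits at least $t(\log t)^{-C}$ distinct sites by time $t$, for all large $t$.
\end{lemma}

\begin{proof}
Under $\bP(\,\cdot\,|\,0\in\mathscr C)$, the environment seen from the walk is stationary and ergodic \cite{DFGW}. So for large $T$ the walk spends a time at least $cT$ in the infinite strong cluster before time $T$.

Let $T$ be dyadic and $N=T^2$. The first bound of Lemma~\ref{nash} uses only (H2). It therefore applies, in every good environment, to the trace on $\sS$, with $h$ replaced by a constant. Since $d\ge2$, the mean time that this trace spends at a given site before time $T$ is $\lesssim1$, from any starting point. By the Markov property, this time has an exponential tail on a scale $\lesssim1$. So, outside an event of negligible probability, the walk spends a time $\lesssim1$ at each site of $\sS$ before time $T$. The Borel--Cantelli lemma concludes the proof.
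\end{proof}

Put $\eps_j=2^{-j}$ and $q_j=F(\eps_j)-F(\eps_{j+1})$. The set $J=\{j\geq 2:q_j\ge F(\eps_j)/j^2\}$ is infinite, for otherwise $F(\eps_j)$ would not tend to zero. For $j\in J$ and a large constant $A$, define
\[
s_j=2^jF(\eps_j)^{-k},\qquad t_j=s_j(\log s_j)^A .
\]
The value $h=2^{j/2}(\log s_j)^{A/2}$ satisfies the inequality in \eqref{defh} for $t=t_j$. Hence
\begin{equation}\label{hj}
h(t_j)\le2^{j/2}(\log t_j)^{A/2}.
\end{equation}

\begin{lemma}\label{held}
If $A$ is large enough, then almost surely on $\{0\in\mathscr C\}$, for all large $j\in J$, the walk is constant on some interval of length $2^j$ contained in $[0,t_j]$.
\end{lemma}

\begin{proof}
Tile $\Z^d$ by cubes of side $5$, with the origin at a corner. We work under the joint law of the environment and the walk, without conditioning on $0\in\mathscr C$. Until the walk first enters a cube $Q$, its path depends only on bonds with an endpoint outside $Q$. So, given this path, the rates inside $Q$ are i.i.d.\ with their original law.

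Consider the event that $k$ prescribed bonds at the centre of $Q$ have rates in $[\eps_j/2,\eps_j)$, the remaining bonds at the centre are closed, and all other bonds inside $Q$ are strong. Its conditional probability is at least $cq_j^k$. On this event, with probability at least $c\eps_j$, the walk goes to the centre without leaving $Q$ and waits there for a time $2^j$. Call such a visit and wait a success. Whether it occurs is decided before the walk enters another new cube.

So the probability that the walk enters more than $m$ cubes, with no success in the first $m$, is at most $\exp(-cm\eps_jq_j^k)$. Take $m=\lfloor t_j(\log t_j)^{-C-1}\rfloor$, with $C$ as in Lemma~\ref{range}. That lemma shows that more than $m$ cubes are entered by time $t_j$, for large $j$. Since $\log s_j\ge j\log2$,
\[
m\,\eps_jq_j^k\ge c\,(\log s_j)^{A-C-1}j^{-2k}\ge j
\]
if $A$ and $j$ are large. The Borel--Cantelli lemma finishes the proof.
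\end{proof}

\begin{proof}[Proof of the lower bounds in Theorems \ref{main} and \ref{BE}]
For a path $w$, let $\Psi_j(w)$ be its smallest oscillation over the intervals $[i2^{j-1},(i+1)2^{j-1})$, $i\in\Z$, that are contained in $[0,t_j]$. By Lemma~\ref{held}, almost surely $\Psi_j(X)=0$ for all large $j\in J$.

Let $r_j=2^{j/2}/\log t_j$. The probability that $B$ oscillates by less than $r_j$ on a given such interval is at most $C\exp(-c(\log t_j)^2)$. There are at most $t_j$ intervals. So almost surely $\Psi_j(B)\ge r_j$ for all large $j\in J$.

The functional $\Psi_j$ is $2$-Lipschitz for the uniform norm. Hence, under any coupling, $\sup_{s\le t_j}|X_s-B_s|\ge r_j/2$ for all large $j\in J$. Together with \eqref{hj}, this is Theorem~\ref{main}(ii).

Finally, let $n=\lceil\sqrt{t_j}\rceil$. Testing against $\min\{\Psi_j,r_j\}/(2n)$, viewed as a function of the rescaled path, gives $d_{\rm BL}(\mu_n^\xi,\mu)\ge r_j/(4n)$ for large $j\in J$. Since $h(n^2)\le2h(t_j)$, the lower bound in Theorem~\ref{BE} follows from \eqref{hj}.
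\end{proof}

\appendix
\section{Auxiliary tools}\label{app}

In the next statement, part (a) is contained in \cite[Theorems 8.18 and 8.21]{Grimmett}, and part (b) is \cite[Proposition 2.3]{BP}. Part (c) is Barlow's volume bound and weak Poincar\'e inequality for balls of the cluster \cite[Section 2]{Barlow}. It is transferred to cubes by the comparison of graph and Euclidean distances in \cite{AP}.

\begin{proposition}\label{perc}
There are $\eps_0,c_0,C_0,\kappa>0$ with $\bP(\xi_e\ge\eps_0)>p_c(d)$ and the following property. Call a bond strong if $\xi_e\ge\eps_0$, and let $\mathscr S$ be the infinite strong cluster. For every $r\ge1$, each of the following events has probability at least $1-C\exp(-cr^\kappa)$.
\begin{enumerate}
\item[(a)] The open cluster and the strong cluster of $0$ are each either infinite or of diameter less than $r$.
\item[(b)] The component of $0$ in $\mathscr C\setminus\mathscr S$, for the open bonds, is empty or has diameter less than $r$.
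\item[(c)] For a given cube $Q$ of side $r$, both inequalities in \eqref{good} hold with $r$ and $\mathscr S$ in place of $R$ and $\sS$.
\end{enumerate}
\end{proposition}

We also use the moment form of the Efron--Stein inequality.

\begin{proposition}[\cite{BBLM}, Theorem 2]\label{BBLM}
Let $Z$ be a function of finitely many independent variables, and let $Z^f$ be its value when the variable of index $f$ is replaced by an independent copy. There is a universal $C$ such that, for all $p\ge2$,
\[
\|Z-\bE Z\|_p\le C\sqrt p\;\Big\|\Big(\sum_f(Z-Z^f)^2\Big)^{1/2}\Big\|_p .
\]
\end{proposition}

The last lemma turns a bound on a ratio of densities into a coupling.

\begin{lemma}\label{gauss}
Let $\gamma$ be a Gaussian law on $\R^d$ with covariance $aI$, and let $\pi$ be a probability measure. Suppose that $(1-\delta)\gamma\le\pi\le(1+\delta)\gamma$ on a Borel set $D$, where $\delta\le c$, and that $\pi(D^c),\gamma(D^c)\le\eta$. Then there is a coupling $(Z,W)$ of $\pi$ and $\gamma$ with $\PP(|Z-W|>C\delta\sqrt a)\le\eta$.
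\end{lemma}

\begin{proof}
Let $A$ be closed. The hypotheses, applied to $A$ and to $A^c$, give
\[
\pi(A)\le\gamma(A)+\delta\min\{\gamma(A),1-\gamma(A)\}+\eta .
\]
Let $A^r$ be the closed Euclidean $r$-neighbourhood of $A$, and let $\Phi$ be the standard normal distribution function. The Gaussian isoperimetric inequality \cite{Borell} states that $\gamma(A^r)\ge\Phi(\Phi^{-1}(\gamma(A))+r/\sqrt a)$. Since $\Phi'\ge c\min\{\Phi,1-\Phi\}$, for $r\le\sqrt a$ we get
\[
\gamma(A^r)\ge\gamma(A)+c\,\frac r{\sqrt a}\min\{\gamma(A),1-\gamma(A)\}.
\]
Thus $\pi(A)\le\gamma(A^r)+\eta$ for $r=C\delta\sqrt a$ and all closed $A$. By Strassen's theorem \cite{Strassen}, this is equivalent to the existence of a coupling in which the Euclidean distance exceeds $r$ with probability at most $\eta$.
\end{proof}

\end{document}
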